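\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\vdim}{vdim}
\newtheorem{mydef}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
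\newtheorem{prop}{Proposition}

\title[Relative unramified stable maps]{Relative unramified stable maps and the Gopakumar--Vafa formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct proper moduli stacks of unramified stable maps relative to a smooth divisor, together with virtual classes and a degeneration formula. For threefolds we show that their virtual classes determine those of relative stable maps by the Gopakumar--Vafa substitution. The identity holds for all curve classes and contact orders, modulo rational equivalence on the Chow variety.
\end{abstract}

\maketitle

\section{Introduction}

A family of immersed curves in a smooth projective variety can acquire ramification points and contracted components. Kim, Kresch and Oh \cite{KKO} avoid both by letting the target break into a Fulton--MacPherson degeneration \cite{FM}. Pandharipande conjectured that, on a threefold, their \emph{unramified stable maps} compute the Gopakumar--Vafa invariants of Fano classes and of primitive Calabi--Yau classes. This was proved by Nesterov \cite{Nes}.

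One of the main tools of Gromov--Witten theory, the degeneration formula \cite{Li}, has had no unramified counterpart. Routis \cite{Rou} introduced the necessary targets, which are Fulton--MacPherson degenerations of expansions, with the stated purpose of constructing relative unramified stable maps. More recently Mok \cite{Mok} constructed logarithmic Fulton--MacPherson spaces for normal crossings pairs, announced work in progress on the corresponding maps, and predicted a degeneration formula.

Here we construct the relative theory for a smooth divisor and prove the degeneration formula in every dimension. We then prove the relative form of Pandharipande's conjecture, as an identity of algebraic cycles. Both the construction and the comparison come from a chain of weighted moduli spaces joined by reduction morphisms, in the spirit of \cite{Has,Rou}.

\subsection{Precise statement of results}

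Let $X$ be a smooth projective variety of dimension $n\geq2$ and let $D\subset X$ be a smooth divisor, possibly empty. Fix a class $\beta\neq0$ in $H_2(X)$ and contact orders $\mu=(\mu_1,\dots,\mu_\ell)$ with sum $D\cdot\beta$. The stack $\Mbar_g$ of relative stable maps with these data has virtual dimension
\[
d=c_1(T_X(-\log D))\cdot\beta+\ell+(n-3)(1-g).
\]

\noindent\textbf{Definition}: A \emph{relative unramified stable map} is a logarithmic map $f:C\to W$ to a Fulton--MacPherson degeneration of an expansion of $(X,D)$ such that
\begin{itemize}
\item no component of $C$ maps into the singular locus or the boundary of $W$;
\item away from these loci, $C$ is smooth and $f$ is an immersion;
\item the stability conditions (b) and (c) of Definition \ref{def:weighted} hold with $w=0$.
\end{itemize}
We write $\cU_g$ for the stack of these maps. For $D=\emptyset$ it is the logarithmic form of the unpointed space of \cite{KKO}.

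\medskip
\noindent\textbf{Main Theorem 1} (Theorems \ref{thm:proper} and \ref{thm:U}): $\cU_g$ is a proper Deligne--Mumford stack with a virtual class of dimension $d$.

\medskip
Let $\mathsf Z=\operatorname{Chow}_\beta(X)\times D^\ell$. Let $\cyc$ send a map to its image cycle and its contact points.

\medskip
\noindent\textbf{Main Theorem 2} (Theorem \ref{thm:GV}): If $n=3$, then
\begin{equation}\label{eq:main}
\sum_g\cyc_*[\Mbar_g]^{\vir}\,u^{2g-2}
=\sum_g\cyc_*[\cU_g]^{\vir}\,u^{2g-2}\left(\frac{\sin(u/2)}{u/2}\right)^{2g-2+d}
\end{equation}
in $A_d(\mathsf Z)((u))$. If $n=2$, or if the curves are connected of genus $0$, then $\cyc_*[\Mbar_g]^{\vir}=\cyc_*[\cU_g]^{\vir}$.

\medskip
Now let $Y\to B$ be a projective morphism from a smooth variety to a smooth curve. Assume it is smooth except over one point $0\in B$, where the fiber is a transverse union $X_1\cup_DX_2$ of smooth varieties. The construction gives a stack $\cU_g(Y/B)$, proper over $B$, whose fiber over $b\ne0$ parametrizes unramified stable maps to $Y_b$.

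\medskip
\noindent\textbf{Main Theorem 3} (Theorem \ref{thm:degen}): For possibly disconnected curves, and after push-forward to the Chow variety of $Y_0$,
\begin{equation}\label{eq:degen}
0^![\cU_g(Y/B)]^{\vir}=\sum\frac{\mu_1\cdots\mu_\ell}{\ell!}\;
\Delta_{D^\ell}^!\Big([\cU_{g_1}(X_1,D)]^{\vir}\times[\cU_{g_2}(X_2,D)]^{\vir}\Big).
\end{equation}
The sum is over splittings $\beta=\beta_1+\beta_2$ in $H_2(Y)$, ordered contact orders $\mu$ common to both factors, and genera with $g=g_1+g_2+\ell-1$.

\medskip
Primary insertions and relative insertions are pulled back from $\mathsf Z$, so \eqref{eq:main} and \eqref{eq:degen} imply the corresponding numerical identities. For $D=\emptyset$ the numerical form of \eqref{eq:main} is Nesterov's formula. Thus \eqref{eq:degen} computes Gopakumar--Vafa invariants of Fano classes and of primitive Calabi--Yau classes from spaces of maps with no contracted components. As in the absolute case, multiple covers are not removed. In other classes the unramified invariants are determined by \eqref{eq:main}, but they need not be integers.

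Interpolating between the two theories by weighting the points of the target is Nesterov's idea. His proof uses Zhou's entangled tails \cite{Zhou} and evaluates a contribution at each wall. We use a different master space, defined by the equations $t_it_i'=z$ and closer to the twisted graph spaces of \cite{CJR}. We also leave alone the contracted components attached to a single immersed branch. With this choice, in the cases covered by Main Theorem 2, no wall contributes (Proposition \ref{prop:wall}). The sine function enters only at the last step, through an integral of Pandharipande \cite{Pan}. We do not use the results of \cite{Nes}.

\medskip
\noindent\textbf{Conventions}: We work over $\CC$, and Chow groups have rational coefficients. Curves may be taken connected throughout, or possibly disconnected with $g=1-\chi(\cO_C)$. In either case every connected component has nonzero class. The map $\cyc$ is defined after seminormalization, which does not change Chow groups. The letter $R$ denotes a complete discrete valuation ring with algebraically closed residue field, fraction field $K$ and valuation $v$. We pass to finite extensions of $R$ without comment, so $v$ takes rational values.

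\section{Weighted stable maps to relative degenerations}

\subsection{The targets}

We treat pairs $(X,D)$ and degenerations $Y\to B$ together. An \emph{expansion} is obtained by inserting a chain of $\PP^1$-bundles over $D$, which we call \emph{levels}. Expansions form a smooth algebraic stack \cite{Li,ACFW}. In the case of a pair, the last copy of $D$ is the \emph{boundary}. A point is \emph{interior} if it is smooth and not on the boundary.

A \emph{target} is obtained from an expansion by repeatedly blowing up an interior point $x$ and attaching the \emph{bubble} $\PP(T_x\oplus1)$ along the exceptional divisor. A bubble with no further bubble attached is an \emph{end}. A \emph{seam} is a divisor along which a level or a bubble is attached.

The stack $\fW$ of targets is defined by the groupoid of \cite[Section 2]{KKO}, with the spaces $X[m]$ replaced by the relative spaces of \cite[Section 3]{Rou} for the interior of the universal expansion. We record what the blowup description of these spaces gives.

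\begin{itemize}
\item[(W1)] $\fW$ is smooth, of dimension $0$ for a pair. Each seam $\Delta$ has a smoothing parameter $t_\Delta$, which is a section of a line bundle $L_\Delta$. These sections cut out a normal crossings divisor. Along $\Delta$ the universal family has local equation $xy=t_\Delta$. In particular it is log smooth.
\item[(W2)] Call some components of the fibers of a family inessential, each being an end, a bubble carrying exactly one bubble, or a level carrying none. Assume that a component is inessential exactly when all components of any specialization of it are. Then the inessential components can be contracted in the family, by forgetting the auxiliary markings on them.
\item[(W3)] Families over $R$ are projective. Suppose an end of the closed fiber is contracted, giving $\cW$. Then the original family is recovered by blowing up $\cW$ along $s\cap\{t_\Delta=0\}$ for some interior section $s$. If $t_\Delta=0$ in $R$, this means blowing up $s$ and attaching a bubble along all of it.
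\end{itemize}

\subsection{Transverse maps and their virtual classes}

We consider basic logarithmic maps $f:C\to W$ from nodal curves to targets \cite{GS,ACMW}, with $\ell$ markings of contact orders $\mu$. We require contracted components to be stable. We call $f$ \emph{transverse} if no component maps into a seam or into the boundary. Then the markings are the only points over the boundary, and the points over a seam are nodes with equal contact orders on the two branches.

The basic monoid of a transverse map is free \cite{Kim,Chen}. It has one generator for each node over the interior and one generator $r_\Delta$ for each seam. We have
\[
t_\Delta=r_\Delta^{\,l_\Delta},
\]
where $l_\Delta$ is the least common multiple of the contact orders along $\Delta$. Forgetting the logarithmic structure satisfies the valuative criterion of properness \cite{GS,ACMW}. So in valuative arguments it is enough to extend the underlying map transversally.

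Let $\fM$ be the stack of transverse maps, and let $\fB$ be the stack of transverse maps to the relative Artin fan $\mathcal A$ of the universal target. The stack $\fB$ is log \'etale over $\fM_{g,\ell}\times\fW$ \cite{AW}. It is smooth because its monoids are free. Over $\fB$, the stack $\fM$ parametrizes sections of the smooth family $W\times_{\mathcal A}C\to C$. We give it the derived structure of a space of sections. Its tangent complex over $\fB$ is $R\Gamma(C,f^*T_W^{\log})$, so $\fM$ is quasi-smooth. This is the obstruction theory of \cite{Kim}. For a pair, the degree of $f^*T_W^{\log}$ is $c_1(T_X(-\log D))\cdot\beta$, so the virtual dimension is $d$.

Derived structures serve only to keep track of obstruction theories. We use three facts about virtual classes of Deligne--Mumford stacks.

\begin{itemize}
\item[(V1)] A quasi-smooth morphism $\phi:F\to N$ of quasi-smooth stacks has a virtual pull-back $\phi^!$. It commutes with proper push-forward and sends $[N]^{\vir}$ to $[F]^{\vir}$ \cite{Man}.
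\item[(V2)] If $\CC^*$ acts on a quasi-smooth stack $M$ of finite type, then after inverting the equivariant parameter, $[M]^{\vir}=\sum_F[F]^{\vir}/e(N_F^{\vir})$. Here $F$ runs over the fixed loci, and their tangent complexes are the fixed parts of that of $M$ \cite{GP,AKLPR}.
\item[(V3)] Let $\fE'\to\fE$ be a proper birational morphism of Deligne--Mumford type between algebraic stacks of pure dimension. If $M$ has a perfect obstruction theory over $\fE$, then the virtual class of $M\times_{\fE}\fE'$ pushes forward to that of $M$ \cite{Cos,HW}.
\end{itemize}

\subsection{Weights}

Let $f:C\to W$ be transverse and let $x\in f(C)$ be an interior point. Suppose $f^{-1}(x)$ has $c$ connected components, whose arithmetic genera add up to $h$ (a point has genus $0$). Suppose the noncontracted components of $C$ have $b$ branches over $x$, whose multiplicities add up to $m=m(x)$.

\begin{mydef}
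The \textbf{branching number} and the \textbf{weight} of $x$ are
\[
\br(x)=2h-2c+b+m,\qquad \wt(x)=m+\br(x).
\]
The point $x$ is \textbf{simple} if $m=c$, that is, if each connected component of $f^{-1}(x)$ meets just one branch and this branch is immersed.
\end{mydef}

A nonsimple point has $m\geq2$ and $\br>0$. We assign to a bubble $P$ the numbers of the point obtained by contracting $P$ and all bubbles beyond it. Thus $b$ is the number of nodes over the seam of $P$, and $m$ is the sum of their contact orders. These numbers are constant in a family in which the seam persists.

An end is a \emph{cone} with vertex $x$ if every component of $C$ over it is either contracted to $x$, or maps by $u\mapsto u^e$ onto a line through $x$ and has nodes only over $x$ and over the seam.

Our tool for studying weights is the branch divisor of a stable map to $\PP^1$ \cite{FP}. It is effective and commutes with base change. Embed $W$ in a projective space, and let $\phi$ be a general ratio of linear forms whose numerator vanishes at $x$. The formula of \cite{FP} shows that the branch divisor of $\phi\circ f$ has multiplicity $\br(x)$ at $0$. The local degree of $\phi\circ f$ along $f^{-1}(x)$ is $m(x)$. For a special $\phi$ that contracts no further components, these two numbers can only be larger.

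\begin{lem}\label{lem:weights}
\begin{enumerate}
\item In a family of transverse maps over $R$, an interior point $y$ of the generic fiber with $\br(y)>0$ specializes to an interior point.
\item If $y$ runs over the points specializing to a given interior point $x$, then $m(y)\le m(x)$ and $\sum\br(y)\le\br(x)$. If $x$ is simple, so is every $y$.
\item If $x$ is an interior point of an end $P$, then $\wt(x)\le\wt(P)$. Equality holds exactly when $P$ is a cone with vertex $x$. If $P$ is simple, so is $x$.
\end{enumerate}
\end{lem}

\noindent\textbf{Proof}: (1) Near a point of $C$ over a seam or the boundary, $f^*\Omega^{\log}_W\to\omega_C^{\log}$ is surjective, and every node lies over a seam. So nearby interior points have $\br=0$.

(2) Choose $\phi$ general for $x$. The branch divisor is flat over $R$, and the local degree along a connected component of a fiber is upper semicontinuous. This gives all three claims.

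(3) The curve in $P\cong\PP^n$ has degree $m(P)$. Hence $m(x)\le m(P)$, with equality only if its image is a union of lines through $x$. Applied to each connected component, this also proves the last claim. By Riemann--Hurwitz, a general linear function $\phi$ on the interior of $P$ has a branch divisor of degree $\br(P)$ in $\mathbb A^1$. So $\br(x)\le\br(P)$, with equality exactly when $\phi\circ f$ is \'etale over $\mathbb A^1\setminus\{\phi(x)\}$. Both equalities hold exactly for a cone with vertex $x$. \qed

\subsection{The weighted moduli spaces}

A bubble carrying exactly one bubble, or a level carrying none, is a $\PP^1$-bundle over a seam. We call such a component \emph{trivial} if the curve over it is a disjoint union of covers $u\mapsto u^e$ of fibers.

\begin{mydef}\label{def:weighted}
Let $w\geq0$ be an integer. A transverse map is \textbf{$w$-stable} if
\begin{itemize}
\item[(a)] every nonsimple interior point has weight at most $w$;
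\item[(b)] every end is nonsimple and has weight greater than $w$;
\item[(c)] no component of the target is trivial.
\end{itemize}
We denote the stack of $w$-stable maps of genus $g$ by $\cM_{w,g}$, or by $\cM_w$. The stack $\cU_g$ is the locus in $\cM_{0,g}$ of maps with no contracted component.
\end{mydef}

These conditions define an open substack of $\fM$. They are constructible, and (a) and (b) are preserved by generization because of Lemma \ref{lem:weights}. For (c), suppose that a component of the generic fiber is trivial. Each connected component of the curve over it has genus $0$, has two special points, and is contracted by the projection to the seam. Its limit has the same properties. So any bubble that appears in the limit of this component has branching number $0$, which (b) excludes. The limit is therefore a chain of trivial components.

Contracting all bubbles of a $w$-stable map gives a relative stable map. We take $\Mbar_g$ to be Kim's stack of such maps. It is Deligne--Mumford and proper (over $B$, for a degeneration) \cite{Kim,Chen}, and its virtual class pushes forward to Li's \cite{AMW}. Weights are bounded on $\Mbar_g$. Hence
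\begin{equation}\label{eq:large}
\cM_{w,g}=\Mbar_g\qquad\text{for } w\gg0.
\end{equation}

\section{Reduction morphisms and the master space}

\subsection{The depth of a nonsimple point}

Let $f:\mathcal C\to\cW$ be a family of transverse maps over $R$, and let $x$ be a nonsimple interior point of the closed fiber. For a section $s$ through $x$ and $\delta\in\QQ_{>0}$, the \emph{ball} $B(s,\delta)$ is the set of sections congruent to $s$ modulo an element $t$ with $v(t)=\delta$. The blowup of $\cW$ along $s\cap\{t=0\}$ depends only on the ball, and $f_K$ extends uniquely to a stable map to it. We call the ball \emph{admissible} if this extension is transverse. In that case the new bubble has the same numbers $c,h,b,m$ as $x$.

\begin{lem}\label{lem:depth}
There are a section $s$ and a number $a\in\QQ_{>0}\cup\{\infty\}$ with the following properties.
\begin{enumerate}
\item The admissible balls are the $B(s,\delta)$ with $\delta\le a$.
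\item The bubble of such a ball is a cone if and only if $\delta<a$.
\item $a=\infty$ if and only if a point of the generic fiber of weight $\wt(x)$ specializes to $x$. That point is then $s_K$.
\end{enumerate}
\end{lem}

\noindent\textbf{Proof}: \emph{The center.} Choose \'etale coordinates $z_1,\dots,z_n$ at $x$ that are general ratios of linear forms. Exactly $\br(x)>0$ branch points of $z_j\circ f_K$, counted with multiplicity, specialize to $0$. Let $s_j$ be one of them, and put $s=(s_1,\dots,s_n)$.

Suppose $B(s',\delta)$ is admissible. The function $(z_j-s_j')/t$ is linear on the bubble, and there it has $\br(x)$ branch points in $\mathbb A^1$. Since branch divisors commute with specialization, these account for all the branch points above. In particular $s\in B(s',\delta)$. If the bubble is a cone, each coordinate has a single branch point, so the vertex lies on $s$. We therefore need only consider balls centered at $s$.

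\emph{The number $a$.} Normalize $\mathcal C_K$ at the nodes over $s_K$ and remove the components contracted to $s_K$. What remains maps to the blowup of $\cW$ along $s$. Mark the points over the exceptional divisor $E$, and let $\mathcal C'$ be the stable limit of this marked map. Define the \emph{height} of a component of the closed fiber of $\mathcal C'$ to be the valuation along it of an equation of $E$. Let $a$ be the least positive height, or $\infty$ if there is none.

\emph{The case $\delta\le a$.} The pull-back of $E$ is supported on the markings and the closed fiber. Its equation is therefore a unit times a monomial near each node and each marking. Give the markings height $\infty$. Insert a rational bridge of height $\delta$ at every node or marking where the height passes from below $\delta$ to above $\delta$. The ideal generated by $t$ and the equation of $E$ becomes invertible, so the curve maps to the blowup defined by $B(s,\delta)$. Glue back the stable limit of the part removed, and stabilize.

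Components of height $0$ meet the interior away from the new bubble. Components of height $\delta$ meet the interior of the bubble away from $s$. Components of greater height are contracted to $s$. There are no others, so the ball is admissible.

If $\delta<a$, the only components of height $\delta$ are the bridges, and the bubble is a cone. If $\delta=a$, some component of $\mathcal C'$ has height $\delta$. Were the bubble a cone, this component would cover a line through $s$ and would have only two special points. It would then be an unstable contracted component of $\mathcal C'$, which is impossible.

\emph{The case $\delta>a$.} Suppose $B(s,\delta)$ is admissible. It contains $m(x)$ points of a general level set of a general linear form in the $z_j$. In the bubble of $B(s,a)$ these points all specialize to $s$. So the curve there has multiplicity $m(x)$ at $s$, and its image is a union of lines through $s$. By the first step, all branch points of the first coordinate on this bubble also lie at $s$. Hence the bubble of $B(s,a)$ is a cone, a contradiction. This proves (1) and (2).

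If $a=\infty$, the branches over $x$ are the limits of the branches over $s_K$, with the same multiplicities. So $s_K$ has the same numbers as $x$. Conversely, let $y$ specialize to $x$ and have the same weight. Then $\br(y)=\br(x)$ by Lemma \ref{lem:weights}, so $y=s_K$. If $a$ were finite, $y$ would specialize to a point of weight at least $\wt(x)$ on the bubble of $B(s,a)$. That bubble would be a cone by Lemma \ref{lem:weights}(3), contradicting (2). \qed

\medskip
We also need a version for a bubble that is already present over $K$. Let $f_K:C_K\to\PP^n_K$ be the map to a nonsimple end, with the points over the hyperplane at infinity $H$ marked. For $s\in K^n$ and $\delta=v(t)\in\QQ$, the affine coordinates $(z_j-s_j)/t$ define a model of $\PP^n_K$ over $R$. We call $B(s,\delta)$ admissible if no component of the stable limit in this model maps into $H$.

\begin{lem}\label{lem:depth2}
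There are $s\in K^n$ and $a\in\QQ\cup\{\infty\}$ for which parts (1) and (2) of Lemma \ref{lem:depth} hold. We have $a=\infty$ if and only if $f_K$ is a cone.
\end{lem}

\noindent\textbf{Proof}: Choose linear coordinates that do not vanish at the limits of the points of $f_K(C_K)\cap H$, and define $s$ by branch points as before. Normalize over $s$ and remove the components contracted to $s$. Set aside the connected components that are covers $u\mapsto u^e$ of lines through $s$; each contributes one bridge to every model. Let $\mathcal C'$ be the stable limit of the projection of the rest from $s$ to $H$, with the points over $s$ and over $H$ marked.

The height of a component is now the least valuation of the $z_j-s_j$ along it. Markings over $s$ have height $\infty$ and markings over $H$ have height $-\infty$. Let $a$ be the least height of a component. Then $a=\infty$ exactly when $\mathcal C'$ is empty, that is, when $f_K$ is a cone. The arguments for $\delta\le a$ and for $\delta>a$ are those of Lemma \ref{lem:depth}. \qed

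\subsection{The master space}

Fix $w\geq1$. Let $\fN\subset\fM$ be the open substack defined by condition (a) for $w$, condition (b) for $w-1$, and condition (c). Call a point or an end \emph{critical} if it is nonsimple of weight exactly $w$. Then $\cM_w\subset\fN$ is the locus with no critical end, and $\cM_{w-1}\subset\fN$ is the locus with no critical point. By Lemma \ref{lem:weights}(3), a critical end contains a critical point exactly when it is a cone.

In $\fN$, a bubble of weight $w$ is an end. Otherwise it would carry a bubble of weight at least $w$, and Lemma \ref{lem:weights}(3) would make it trivial. So critical ends can be contracted in families by (W2), and the ends that remain or appear have weight greater than $w$. After stabilizing the source we obtain a morphism
\[
\rho:\fN\longrightarrow\cM_w .
\]

\'Etale locally on $\fN$, let $t_i\in\Gamma(L_i)$ be the smoothing parameters of the critical ends. Form the stack over $\fN\times\mathbb A^1_z$ that parametrizes sections $t_i'\in\Gamma(L_i^{-1})$ with
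\begin{equation}\label{eq:master}
t_i\,t_i'=z\qquad\text{for all } i,
\end{equation}
where the equations are imposed in the derived sense. The local descriptions glue, since $t_i'$ is determined wherever $t_i$ is invertible. Over $z\neq0$ this stack is $\cM_w\times\CC^*$. We extend it over $z=\infty$ as a product.

\begin{mydef}
The \textbf{master space} $\MM$ is the substack defined by the following condition: if $z=0$, every critical point lies on a critical end with $t_i'\neq0$.
\end{mydef}

This condition is open. Indeed, critical points specialize to critical points, and along $z=0$ an end with $t_i'\neq0$ cannot be smoothed. So $\MM$ is quasi-smooth, and its virtual dimension is one more than that of $\cM_w$.

\begin{prop}\label{prop:master}
Assume $\cM_w$ is a Deligne--Mumford stack of finite type. Then so is $\MM$, and $(\rho,z):\MM\to\cM_w\times\PP^1$ is proper.
\end{prop}

\noindent\textbf{Proof}: The number of critical points is bounded on $\cM_w$, and the curves in critical ends have bounded degree and genus. So $\MM$ is of finite type.

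Up to finite groups, an automorphism of a point of $\MM$ is given by maps $y\mapsto\lambda y+y_0$ of the critical ends that preserve the curves in them. Such a map fixes the center of mass of the branch divisor of each coordinate. So the group of an end is infinite only if it consists of all dilations about a point, and then the end is a cone. The vertex of a cone is critical, so $t_i'\neq0$, and dilations rescale $t_i'$. Hence automorphism groups are finite.

For the valuative criterion, take an $R$-point $(f,z)$ of $\cM_w\times\PP^1$ and a lift over $K$. If $z\neq0$ at the closed point, there is nothing to prove. Otherwise $v(z)\in\QQ_{>0}\cup\{\infty\}$. An extension must then have a critical end over each critical point $x$ of the closed fiber of $f$, and no other critical end. We can treat the points $x$ one at a time.

\emph{Case 1: no critical end of the generic fiber lies over a point specializing to $x$.} By (W3) and Lemma \ref{lem:depth}, the end over $x$ is given by a ball $B(s,\delta)$ with $\delta\le a$. Equation \eqref{eq:master} has a solution in $R$ exactly when $\delta\le v(z)$. If $\delta<a$, the end is a cone, so $t'$ must be a unit and $\delta=v(z)$. Thus the only choice is
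\[
\delta=\min(a,v(z)),
\]
and this choice works provided it is finite. If $v(z)=\infty$, every critical point of the generic fiber lies on a critical end, so $a<\infty$ by Lemma \ref{lem:depth}(3).

\emph{Case 2: a critical end of the generic fiber lies over a point $y$ specializing to $x$.} Then $z=0$. By Lemma \ref{lem:depth}(3) the point $y$ is unique and the depth of $x$ is infinite. So the curve outside this end extends transversally to the blowup along the closure of $y$. It remains to choose a model of the end, that is, an admissible ball $B(s,\delta)$ with $s$ and $\delta\le a$ as in Lemma \ref{lem:depth2}. The nodes joining the two parts glue, because their images in the seam are determined by the generic fiber.

In this model $v(t')=\lambda-\delta$, where $\lambda\in\QQ\cup\{\infty\}$ does not depend on $\delta$. As in Case 1, the only choice is $\delta=\min(a,\lambda)$. It is finite, since the generic end cannot be a cone with $t'=0$.

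In both cases the closed fiber lies in $\fN$. Condition (a) follows from Lemma \ref{lem:weights}(3). For (c), the component carrying $x$ could become trivial only if it were an end of $f$ of weight $w$, and $f$ has none. \qed

\begin{thm}\label{thm:proper}
For every $w\geq0$, the stack $\cM_w$ is Deligne--Mumford and proper (over $B$, for a degeneration), and it carries a virtual class. For $w\geq1$ there is a reduction morphism $\rho:\cM_{w-1}\to\cM_w$, which contracts the ends of weight $w$.
\end{thm}

\noindent\textbf{Proof}: The stack $\cM_{w-1}$ is the closed substack of $\MM$ where $z$ and all $t_i'$ vanish. Apply Proposition \ref{prop:master} and descend on $w$, starting from \eqref{eq:large}. \qed

\subsection{Crossing a wall}

From now until Section \ref{sec:degen}, statements about $\cyc$ concern a pair $(X,D)$.

\begin{prop}\label{prop:wall}
Suppose that $n\le3$, or that the curves are connected of genus $0$. Then
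\[
\cyc_*[\cM_{w-1}]^{\vir}=\cyc_*[\cM_w]^{\vir}\quad\text{in } A_d(\mathsf Z).
\]
\end{prop}

\noindent\textbf{Proof}: Let $\CC^*$ act on $\MM$ by scaling $z$ and all the $t_i'$, with equivariant parameter $\epsilon$. The map $\cyc$ is proper and invariant, so $\cyc_*[\MM]^{\vir}$ is a polynomial in $\epsilon$. We compute its coefficient of $\epsilon^{-1}$ by (V2). This coefficient is a class of dimension $d$, and it is zero.

The fixed locus over $z=\infty$ is $\cM_w$. It contributes $-\cyc_*[\cM_w]^{\vir}$.

A point over $z=0$ is fixed exactly when $t_i'=0$ on every critical end that is not a cone. On this locus the number $k$ of critical cones is locally constant, because having $t_i'\neq0$ and not being a cone are complementary open conditions.

The part with $k=0$ is $\cM_{w-1}$. Its virtual normal bundle comes from the coordinates $z,t_i'$ and the equations \eqref{eq:master}. It has rank $1$, and all its weights equal $1$. So the inverse of its Euler class is $\epsilon^{-1}$ plus terms of positive codimension, and it contributes $\cyc_*[\cM_{w-1}]^{\vir}$.

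Let $F$ be a connected fixed locus with $k\geq1$. We show that it contributes nothing. After a finite \'etale cover we may order the cones and the nodes over their seams. For a cone, $t_i'$ is invertible, so $L_i|_F$ has nonzero weight. The invariant section $r_\Delta$ therefore vanishes on the derived stack $F$, and we may cut off the $k$ cones. What remains is a transverse map
\[
f^\circ:C^\circ\to W^\circ,
\]
where $W^\circ$ is a target blown up at $k$ distinct interior points, with the exceptional divisors added to the boundary.

Let $\cN$ be the quasi-smooth stack of such maps, in which the $k$ points are allowed to move. Cutting gives $\phi:F\to\cN$. The map $f^\circ$ has finitely many automorphisms, because $\rho(f)$ does. So we may take $\cN$ to be Deligne--Mumford and of finite type.

\medskip
\emph{Claim}: $\phi$ is quasi-smooth.

\emph{Proof of Claim}: Both stacks are quasi-smooth, so we must show that $\phi$ is surjective on obstruction spaces. The obstruction space of $\cN$ is a quotient of $H^1(C^\circ,f^*T^{\log})$. The restriction map
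\[
H^1(C,f^*T^{\log})\longrightarrow H^1(C^\circ,f^*T^{\log})
\]
is surjective since $C$ is a curve. It is equivariant, and $\CC^*$ acts trivially on its target. So the fixed part of the source already surjects. That fixed part maps to the obstruction space of $\cN$ through the obstruction space of $F$. This proves the claim.

\medskip
Next we compute the virtual dimension of $\cN$. Cutting off a cone with numbers $c,h,b,m$ has the following effects:
\begin{itemize}
\item the position of the point adds $n$ parameters, and there are $b$ new markings;
\item $\deg f^*T^{\log}$ drops by $nm$, since $c_1(T_{\PP^n}(-\log H))=nH$;
\item $\chi(\cO_C)$ increases by $b+h-c$.
\end{itemize}
Therefore
\[
\vdim\cN-d=\sum_{\text{cones}}\big(n+b-nm+(n-3)(b+h-c)\big).
\]
Each cone is nonsimple, so $1\le c<m$ and $b\le m$. For $n=3$ each term is at most $3-2m$. For $n=2$ it equals $2-2m+c-h\le1-m$. For $n\geq3$ and $h=0$ it is again at most $3-2m$. In all these cases $\vdim\cN<d$.

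Represent $[\cN]^{\vir}$ by a cycle on a closed substack $Z$ of dimension less than $d$. By the claim and (V1), $[F]^{\vir}$ is supported on $\phi^{-1}(Z)$, and so is $[F]^{\vir}/e(N_F^{\vir})$. The map $\cyc$ is constant on the fibers of $\phi$, since the cones are contracted in $X$. Hence $\cyc(\phi^{-1}(Z))$ has dimension less than $d$, and $F$ contributes zero to $A_d(\mathsf Z)$. \qed

\section{The Gopakumar--Vafa formula}

\subsection{Contracted tails}

All interior points of a map in $\cM_0$ are simple. Such a map is therefore obtained by attaching contracted \emph{tails} to a map $f:C\to W$ that is an immersion of a smooth curve over the interior. Each tail meets $C$ in one point. The logarithmic differential of $f$ vanishes nowhere, so
\[
N=f^*T_W^{\log}/T_C^{\log}
\]
is a vector bundle of rank $n-1$. For a threefold pair and $C$ of genus $g$,
\begin{equation}\label{eq:degN}
\deg N=2g-2+d .
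\end{equation}

Removing the tails may leave trivial components. Let $\fU_g$ be defined like $\cU_g$, but without condition (c). Let $\cP_{g,h}$ be the derived stack over $\fU_g$ of degree one stable maps $\nu:C'\to C$ such that
\begin{itemize}
\item $C'$ has genus $g+h$;
\item $\nu$ is an isomorphism near the nodes and markings of $C$;
\item every trivial component of the target carries a tail.
\end{itemize}
The spaces $H^0(C,R^1\nu_*\cO_{C'}\otimes N)$ form a vector bundle $V$ of rank $h(n-1)$ on $\cP_{g,h}$.

\begin{lem}\label{lem:tails}
The map $(f,\nu)\mapsto f\circ\nu$ identifies the underlying stack of $\cM_{0,G}$ with that of $\bigsqcup_{g+h=G}\cP_{g,h}$. Under this identification,
\[
[\cM_{0,G}]^{\vir}=\sum_{g+h=G}e(V)\cap[\cP_{g,h}]^{\vir}.
\]
\end{lem}

\noindent\textbf{Proof}: The map is bijective on geometric points and on automorphism groups. It is strict, because the basic monoids on both sides are generated by the interior nodes and the seams. We compare logarithmic tangent complexes over $\fW$. They are
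\begin{align*}
T_{\cM_0}&=R\Gamma\big(C',[T^{\log}_{C'}\to\nu^*f^*T_W^{\log}]\big),\\
T_{\cP/\fU}&=R\Gamma\big(C',[T^{\log}_{C'}\to\nu^*T_C^{\log}]\big),\qquad
T_{\fU}=R\Gamma(C,N).
\end{align*}
So the tangent complex of $\cP_{g,h}\to\cM_0$ is the fiber of $R\Gamma(C,N)\to R\Gamma(C',\nu^*N)$. By the projection formula this is $V[-2]$.

A morphism whose tangent complex is concentrated in degree $2$ is \'etale on underlying stacks. So our map is an isomorphism on them. Moreover, the obstruction bundle stack of $\cP_{g,h}$ is a subbundle stack of that of $\cM_0$, with quotient $V$, and it contains the intrinsic normal cone. The formula follows by excess intersection. \qed

\begin{thm}\label{thm:U}
The stack $\cU_g$ is Deligne--Mumford and proper (over $B$, for a degeneration), and it carries a virtual class. For a pair this class has dimension $d$.
\end{thm}

\noindent\textbf{Proof}: By Lemma \ref{lem:tails}, $\cU_g=\cP_{g,0}$ is open and closed in $\cM_{0,g}$. Apply Theorem \ref{thm:proper}. \qed

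\medskip
Forgetting the tails and contracting the trivial components gives a morphism $q:\cP_{g,h}\to\cU_g$. It commutes with $\cyc$. Write $S(u)=\sin(u/2)/(u/2)$.

\begin{lem}\label{lem:sine}
For a pair with $n=3$,
\[
\sum_{h\geq0}u^{2h}\,q_*\big(e(V)\cap[\cP_{g,h}]^{\vir}\big)=S(u)^{2g-2+d}\,[\cU_g]^{\vir}.
\]
For $n=2$ the terms with $h>0$ vanish.
\end{lem}

\noindent\textbf{Proof}: We first replace $\cP_{g,h}$ by a stack that depends only on the curve $C$. Let $\fE\to\fB$ parametrize insertions of chains of rational bridges at the nodes and markings of $C$. It is flat over $\fB$ and contains $\fB$ as a dense open substack. Let $\cQ\to\cU_g\times_\fB\fE$ parametrize degree one stable maps of genus $g+h$ to the resulting curve, with tails away from the special points and at least one tail on each bridge.

Then $\cQ$ is the stack of degree one logarithmic stable maps to the fibers of the universal curve of $\cU_g$. It is pulled back from $\fM_{g,\ell}$, and it is proper and quasi-smooth over $\cU_g$, of relative virtual dimension $2h$. The bundle $V$ is defined on $\cQ$.

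Let $\fE'\to\fB$ parametrize insertions of trivial components in the target, together with the bridges of the source above them and a choice of \emph{occupied} bridges, at least one over each inserted component. Inserting trivial components is pulled back from the Artin fan, and it does not change $R\Gamma(C,f^*T^{\log})$. Contracting the unoccupied bridges gives $\fE'\to\fE$, and
\[
\cP_{g,h}=\cQ\times_{\fE}\fE',
\]
compatibly with obstruction theories and with $V$.

Tropically, a point of $\fE$ is a choice of points on the edges and legs of the dual graph of $C$. Its unique lift to $\fE'$ subdivides the target at the images of these points, and subdivides the source at all their preimages. Thus $\fE'\to\fE$ is the subdivision that orders the images, followed by a root construction. This is the comparison of expanded and unexpanded maps in \cite{AMW}. The morphism is proper and birational, so by (V3) we may replace $\cP_{g,h}$ by $\cQ$.

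Let $\pi:\cQ\to\cU_g$ be the projection. The operation $\alpha\mapsto\pi_*(e(V)\cap\pi^!\alpha)$ preserves supports and raises dimension by $(3-n)h$. So it vanishes for $n=2$ and $h>0$. For $n=3$ it multiplies an irreducible cycle by the number
\[
c_h(C,N)=\int_{[\cQ_C]^{\vir}}e(V),
\]
computed on the fiber at a general point of the cycle.

This number is defined for any marked nodal curve with a bundle of rank $2$, and it is deformation invariant. Bundles on nodal curves are unobstructed, so we may assume $C$ is smooth. The series $\sum c_hu^{2h}$ is multiplicative over connected components. If $C$ has no markings, Pandharipande's formula for degenerate contributions \cite{Pan} states that
\[
\sum_hc_h(C,N)\,u^{2h}=S(u)^{\deg N}.
\]
By Li's degeneration formula \cite{Li}, the series is also multiplicative under gluing at markings. Gluing two copies of $(\PP^1,\infty)$ with the trivial bundle shows that their series has square $1$, so it equals $1$. Gluing such a copy to each marking of $C$ shows that the formula holds with markings as well. Now use \eqref{eq:degN}. \qed

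\subsection{The comparison}

\begin{thm}\label{thm:GV}
Identity \eqref{eq:main} holds for every smooth projective threefold $X$, every smooth divisor $D$, and all $\beta$ and $\mu$. If $n=2$, or if the curves are connected of genus $0$, then $\cyc_*[\Mbar_g]^{\vir}=\cyc_*[\cU_g]^{\vir}$.
\end{thm}

\noindent\textbf{Proof}: By \eqref{eq:large} and Proposition \ref{prop:wall}, we have $\cyc_*[\Mbar_G]^{\vir}=\cyc_*[\cM_{0,G}]^{\vir}$. By Lemma \ref{lem:tails} this equals
\[
\sum_{g+h=G}\cyc_*q_*\big(e(V)\cap[\cP_{g,h}]^{\vir}\big).
\]
For $n=3$, multiply by $u^{2G-2}$, sum over $G$ and apply Lemma \ref{lem:sine}. For $n=2$ the same lemma leaves only the term $h=0$. For connected curves of genus $0$ there is no other term. \qed

\section{The degeneration formula}\label{sec:degen}

Let $Y\to B$ be as in the introduction, with fibers of any dimension $n\geq2$. In this section curves may be disconnected, and the curve on one side may be empty. For $b\neq0$, base change gives $b^![\cU_g(Y/B)]^{\vir}=[\cU_g(Y_b)]^{\vir}$, summed over the classes in $Y_b$ that map to $\beta$.

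\begin{thm}\label{thm:degen}
Identity \eqref{eq:degen} holds. It also holds for connected curves, if the right side is restricted to the locus where the glued curve is connected.
\end{thm}

\noindent\textbf{Proof}: We follow the argument for expanded degenerations in \cite{Chen,AF}. On the smooth stack $\fB$, a local parameter at $0\in B$ pulls back to a unit times
\[
\prod_\Delta t_\Delta=\prod_\Delta r_\Delta^{\,l_\Delta},
\]
where $\Delta$ runs over the seams of the underlying expansion. The seams of bubbles do not occur, since a bubble can be smoothed within a fixed expansion.

Let $\cU'$ parametrize maps in $\cU_g(Y/B)$ together with one such seam, the equation $r_\Delta=0$, and an ordering of the $\ell$ nodes over $\Delta$. Virtual pull-back from $\fB$ commutes with divisors and with proper push-forward. So $0^![\cU_g(Y/B)]^{\vir}$ is the push-forward of
\[
\frac{l_\Delta}{\ell!}\,[\cU']^{\vir}.
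\]

Bubbles are attached at interior points, so they are disjoint from $\Delta$. A target with a chosen seam is therefore a target for $(X_1,D)$ together with a target for $(X_2,D)$. Each condition defining $\cU$ concerns a single component of the target. Hence a glued map is unramified and stable exactly when both halves are. Cutting along $\Delta$ gives
\[
\gamma:\cU'\longrightarrow\bigsqcup\ \cU_{g_1}(X_1,D)\times_{D^\ell}\cU_{g_2}(X_2,D).
\]

The fiber of $\gamma$ consists of the basic logarithmic structures on the glued map. Such a structure is given by an $l_\Delta$-th root $L$ of $L_\Delta$ and, for each $i$, an identification of $L^{l_\Delta/\mu_i}$ with the smoothing line of the $i$-th node. The $\mu_i$-th power of this identification is prescribed by $f$. Thus $\gamma$ is proper and \'etale, of degree $\mu_1\cdots\mu_\ell/l_\Delta$.

The obstruction theories are compared by the sequence
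\[
0\to f^*T_W^{\log}\to f_1^*T_{W_1}^{\log}\oplus f_2^*T_{W_2}^{\log}\to\bigoplus_{i=1}^{\ell}T_W^{\log}|_{f(q_i)}\to0,
\]
where the $q_i$ are the nodes over $\Delta$. Each summand on the right is an extension of $T_D$ by a trivial line. The line accounts for gluing the maps to the Artin fan, and $T_D$ is the normal bundle of the diagonal of $D$. This comparison takes place near $\Delta$, where our targets are ordinary expansions, so it is the compatibility proved in \cite{Chen,AF}. It gives
\[
[\cU']^{\vir}=\gamma^*\Delta_{D^\ell}^!\big([\cU_{g_1}(X_1,D)]^{\vir}\times[\cU_{g_2}(X_2,D)]^{\vir}\big).
\]
Multiplying the degree of $\gamma$ by $l_\Delta/\ell!$ gives \eqref{eq:degen}. Connectedness of the glued curve is an open and closed condition, which proves the last statement. \qed

\medskip
\noindent\textbf{Remark}: For threefolds, \eqref{eq:main} carries \eqref{eq:degen} to Li's formula. Indeed, $d=d_1+d_2-2\ell$ and $2g-2=(2g_1-2)+(2g_2-2)+2\ell$, so the exponent $2g-2+d$ is additive under gluing.

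\end{document}
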